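\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\rmd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Toda Multiplicative Chaos is the Spectral Measure\\ of the Muttalib--Borodin $\beta$ Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
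By a theorem of Chhaibi and Najnudel, the spectral measure of the circular $\beta$ ensemble is a Gaussian multiplicative chaos when $\beta\ge2$. We prove that there is such a correspondence in every rank and for every $\beta>0$. Take $r$ chaos measures whose fields are correlated through the Cartan matrix of $\mathfrak{sl}_{r+1}$, as in Toda conformal field theory, and place them alternately on the two half-lines. Their iterated Cauchy transforms are the spectral measures of a two-diagonal matrix whose entries are independent Gamma variables. This describes the joint law of the $r$ measures, up to their normalizations, in the subcritical, critical and dual phases. The zeros of the associated multiple orthogonal polynomials form a $\beta$-deformation of the Muttalib--Borodin ensemble. The spectral measures have exact dimension $1-2/\beta$ for $\beta>2$ and are atomic for $\beta<2$. The proof rests on integration by parts in the position of a size-biased point and uses no asymptotics of polynomials.
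\end{abstract}

\section{Introduction}

\subsection{Spectral measures and multiplicative chaos}

The circular $\beta$ ensembles of all sizes can be built from one sequence of independent Verblunsky coefficients \cite{KN}, and this sequence defines a random measure on the circle. Vir\'ag \cite{Vir} asked how the measure is related to Liouville quantum gravity. Alberts and Normand \cite{AN} used size-biasing to give a probabilistic proof of Simon's theorem that its dimension is $1-2/\beta$ for $\beta\ge 2$. Chhaibi and Najnudel \cite{CN} showed that in this range it is exactly a normalized Gaussian multiplicative chaos. For $\beta<2$ they predicted a relation with the atomic, or dual, chaos of \cite{BJRV}. The identity of \cite{CN} has since entered the study of the characteristic polynomial \cite{LN}; see \cite{LNPZ} for recent work on the critical chaos.

These results involve one field, one measure and a unitary operator, and their proofs depend on the Szeg\H o recursion and on rotation invariance. It is natural to ask whether the identity is a coincidence of that setting. On the side of the field there is a canonical place to look. Liouville theory is the rank one member of the family of Toda theories, which were constructed probabilistically in \cite{CRV} and, with a boundary, in \cite{CH}. In rank $r$ they involve $r$ correlated chaos measures, one for each simple root. The exact results that we know of in higher rank, such as the $\mathfrak{sl}_3$ three-point formula \cite{Cer}, concern integrals of these measures. Here we find the joint law of the measures themselves, by identifying them with the spectral data of a random matrix.

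Throughout the paper we fix an integer $r\ge1$, a number $\beta>0$, and a sequence
\[
0<\lambda_0<\lambda_1<\lambda_2<\cdots,\qquad \lambda_{n+r}=\lambda_n+1 .
\]
We put $g=2/\beta$.

\subsection{Toda chaos}

Let $Y_1,\dots,Y_{r+1}$ be independent centered Gaussian fields on the unit circle with covariance $-\log|z-z'|$. Regard them as fields on $\R$ through $z=(\mathrm i-x)/(\mathrm i+x)$. For $1\le i\le r$ define
\[
X_i(u)=\sqrt g\,(Y_i-Y_{i+1})\big((-1)^{i-1}e^u\big),\qquad u\in\R .
\]
Thus $X_i$ is the component of a boundary free field along the $i$th simple root, read on the positive or negative half-line in logarithmic coordinates. With $\eta(u)=\frac12\log\cosh u$,
\begin{equation}\label{eq:cov}
\begin{aligned}
\Cov(X_i(u),X_i(v))&=2g\big(-\log|2\sinh\tfrac{u-v}2|+\eta(u)+\eta(v)\big),\\
\Cov(X_i(u),X_{i\pm1}(v))&=-g\big(-\log(2\cosh\tfrac{u-v}2)+\eta(u)+\eta(v)\big),
\end{aligned}
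\end{equation}
and the other covariances vanish. Let $X_i^\eps$ be the convolution of $X_i$ with $\eps^{-1}\psi(\cdot/\eps)$, where $\psi$ is a smooth, even, compactly supported probability density. Put
\[
U_1(u)=\lambda_{r-1}u-e^u,\qquad U_i(u)=(\lambda_{r-i}-\lambda_{r-i+1})\,u\quad(2\le i\le r).
\]

\begin{definition}\label{def:chaos}
The \textbf{Toda chaos} is the following family $(\mu_1,\dots,\mu_r)$ of random measures on $\R$. For $\beta\ge2$ it is the limit as $\eps\to0$ of
\[
\mu_i^\eps(\rmd u)=C_\eps\, e^{X_i^\eps(u)+U_i(u)}\,\rmd u,
\]
where $C_\eps=\eps^g$ if $\beta>2$ and $C_\eps=\eps\sqrt{\log(1/\eps)}$ if $\beta=2$. For $\beta<2$ let $M_i$ be the limit of
\[
M_i^\eps(\rmd u)=\eps^{1/g}e^{(X_i^\eps(u)+U_i(u))/g}\,\rmd u .
\]
Then $\mu_i=\sum w\,\delta_u$, where, given the fields, the pairs $(u,w)$ form a Poisson process of intensity $M_i(\rmd u)\,w^{-1-1/g}\rmd w$, independently for each $i$.
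\end{definition}

The limits exist in probability in the vague topology, have full support and have no atoms. See \cite{Ber,RV} for the subcritical case and \cite{DRSV,JSW,Pow} for the critical case. For $\beta<2$ each $\mu_i$ is the dual chaos of \cite{BJRV}. Each field separately has the strength $\gamma^2=8/\beta$ in the notation of \cite{AN}.

Let $\kappa(u,v)=1/(1+e^{u-v})$. For $1\le d\le r$ define a measure $\nu_{r-d}$ on $(0,\infty)$ by
\begin{equation}\label{eq:nu}
\nu_{r-d}(f)=\int_{\R^d}f(e^{u_1})\,\Pi_d(\mathbf u)\,\mu_1(\rmd u_1)\cdots\mu_d(\rmd u_d),
\qquad \Pi_d(\mathbf u)=\prod_{i=1}^{d-1}\kappa(u_i,u_{i+1}).
\end{equation}
In the variables $x_i=(-1)^{i-1}e^{u_i}$ we have $\kappa(u_i,u_{i+1})=|x_{i+1}|/|x_i-x_{i+1}|$. So the $\nu_j$ are iterated Cauchy transforms, and they form the \textbf{Nikishin system} \cite{Nik} generated by $\mu_1,|x_2|\mu_2,\dots,|x_r|\mu_r$.

\subsection{Results}

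\subsubsection{The law of the chaos}

For a sequence $\zeta=(\zeta_\ell)_{\ell\ge0}$ let $T=T(\zeta)$ be the infinite matrix whose only nonzero entries are
\[
T_{\ell,\ell+1}=1,\qquad T_{\ell+r,\ell}=\zeta_\ell\qquad(\ell\ge0).
\]
Probability measures $\hat\nu_0,\dots,\hat\nu_{r-1}$ on $[0,\infty)$ are \textbf{spectral measures} of $T$ if
\begin{equation}\label{eq:spec}
\int x^p\,\hat\nu_j(\rmd x)=\big(T^{(r+1)p}\big)_{jj}\qquad(p\ge0,\ 0\le j<r).
\end{equation}
The deterministic theory of these matrices and their relation to Nikishin systems is developed in \cite{AKV,DL,LM}.

We write $\ell=[k,n]$ when $\ell=k+(r+1)n$ with $0\le k\le r$, and we set
\[
w_{[0,n]}=\lambda_n,\qquad w_{[k,n]}=\lambda_{k+n}-\lambda_{k-1}\quad(1\le k\le r).
\]
Let $\Gamma_\beta(w)$ be the law on $(0,\infty)$ with density proportional to $y^{\beta w/2-1}e^{-\beta y/2}$.

\begin{theorem}\label{th:main}
Let $r\ge1$ and $\beta>0$. Almost surely the measures $\nu_0,\dots,\nu_{r-1}$ are finite, and there is a unique positive sequence $\zeta$ such that the measures $\nu_j/\nu_j(1)$ are spectral measures of $T(\zeta)$. The variables $\zeta_\ell$ are independent, and
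\[
\zeta_\ell\sim\Gamma_\beta(w_\ell).
\]
Conversely, almost surely $T(\zeta)$ has no other spectral measures, and $\zeta$ determines each of $\mu_1,\dots,\mu_r$ up to a constant factor.
\end{theorem}

The independent Gamma variables are therefore a complete system of coordinates for the Toda chaos modulo normalization. The mean of $\nu_j/\nu_j(1)$, for instance, is $\zeta_0+\dots+\zeta_j$.

When $r=1$ the $\zeta_\ell$ are, up to scale, the squared entries of the bidiagonal Laguerre model of Dumitriu and Edelman \cite{DE}, listed in increasing order of their parameters. The theorem is then the half-line counterpart of \cite{CN}. Our main interest is in $r\ge2$, where the operator is not self-adjoint and the chaos measures interact.

The theorem transfers the known geometry of chaos to the random operator.

\begin{corollary}\label{cor:dim}
Let the $\zeta_\ell\sim\Gamma_\beta(w_\ell)$ be independent. Almost surely $T(\zeta)$ has unique spectral measures. They are mutually absolutely continuous, with continuous densities on $(0,\infty)$. They have exact Hausdorff dimension $1-2/\beta$ if $\beta>2$, have no atoms if $\beta=2$, and are purely atomic if $\beta<2$.
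\end{corollary}

\subsubsection{The finite ensembles}

The polynomial $\pi_n$ defined by
\[
\pi_n(z^{r+1})=\det\big(z-(T_{\ell,\ell'})_{0\le \ell,\ell'<(r+1)n}\big)
\]
is the $n$th monic multiple orthogonal polynomial of the system \eqref{eq:nu}; see Section \ref{sec:rec}. The next result says which random matrix ensemble its zeros form.

\begin{theorem}\label{th:zeros}
The zeros $x_1>\dots>x_n$ of $\pi_n$ are positive, and
\begin{equation}\label{eq:step}
\frac{\pi_{n+1}(x)}{x\,\pi_n(x)}=1-\frac{y_0}{x}-\sum_{a=1}^n\frac{y_a}{x-x_a},
\end{equation}
where $y_0\sim\Gamma_\beta(\lambda_n)$ and $y_1,\dots,y_n\sim\Gamma_\beta(1)$ are independent of each other and of $\pi_n$. This determines the law of each $\pi_n$. For $\beta=2$ and $\lambda_j=\lambda_0+j/r$ the zeros have density proportional to
\begin{equation}\label{eq:MB}
\prod_{a<b}(x_a-x_b)\big(x_a^{1/r}-x_b^{1/r}\big)\prod_a x_a^{\lambda_0-1}e^{-x_a}.
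\end{equation}
\end{theorem}

The density \eqref{eq:MB} is the Laguerre Muttalib--Borodin ensemble \cite{Mut,Bor} with parameter $1/r$. Random rational functions of the form \eqref{eq:step} were used by Forrester and Rains \cite{FR} to construct $\beta$ ensembles. At $\beta=2$ they describe the triangular matrices of Cheliotis \cite{Che}, as shown by Forrester and Wang \cite{FW}. For general $\beta$ we call the law defined by \eqref{eq:step} the Muttalib--Borodin $\beta$ ensemble. Together, the two theorems say that the determinantal ensemble \eqref{eq:MB} is exactly the set of zeros of a multiple orthogonal polynomial of the \emph{critical} Toda chaos.

\subsubsection{Method}

As in \cite{AN}, we pick a point from the random measure and reverse the order of the two sources of randomness. The new step is to differentiate with respect to the position of the point. In higher rank the point becomes a string $(u_1,\dots,u_d)$ from \eqref{eq:nu}, which is translated rigidly. Two strings interact through many singular terms, but the Cartan covariance makes all of them cancel except those involving the first points. The outcome is a closed identity for the moments of the $\nu_j$, which involves a quadratic bracket. In the coordinates $\zeta_\ell$ it becomes Stein's equation for the Gamma law.

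Several ingredients have a history. Integration by parts in Selberg integrals goes back to Aomoto \cite{Ao}, and Fyodorov and Le Doussal \cite{FLD} used the continuation of Selberg averages to predict moments of normalized chaos. Products of Cauchy kernels along strings are the weight functions of Schechtman and Varchenko \cite{SV}. Brackets of the kind used below, and the fact that Hankel-type minors are log-canonical for them, are familiar from Toda lattices and cluster varieties \cite{FG,GSV,FKRD}. Lax matrices with independent Gamma entries occur as Gibbs measures of integrable lattices \cite{GGGM}. We prove directly the identities that we need.

\subsection{Outline}

Section \ref{sec:alg} is deterministic. It introduces the recurrence coefficients and computes their brackets. Section \ref{sec:ibp} proves the integration by parts formula for the chaos in all three phases. Section \ref{sec:law} deduces Theorem \ref{th:main} and Corollary \ref{cor:dim}, and Section \ref{sec:zeros} proves Theorem \ref{th:zeros}.

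\section{Background on Multiple Orthogonal Polynomials}\label{sec:alg}

\subsection{Moments and recurrence coefficients}\label{sec:rec}

In this section $m_0,m_1,\dots$ are independent variables, and $m_n=0$ for $n<0$. For $j\in\Z$ let $\nu_j$ be the linear functional on polynomials given by
\begin{equation}\label{eq:mom}
\nu_j(x^p)=m_{j+rp}.
\end{equation}
Later the $m_n$ will be the moments of the measures \eqref{eq:nu}. Let $\bar n\in\{0,\dots,r-1\}$ be the residue of $n$ modulo $r$. A \emph{rescaling} multiplies each $m_n$ by a positive constant that depends only on $\bar n$. The normalized moments $\hat m_n=m_n/m_{\bar n}$ are invariant under rescaling.

For $\ell=[k,n]$ put
\[
\tau_\ell=\det\big(\nu_{k+j}(x^p)\big)_{0\le p,j\le n},\qquad
h_\ell=\frac{\tau_\ell}{\tau_{\ell-r-1}},\qquad
\xi_\ell=\frac{\tau_\ell}{\tau_{\ell-1}},\qquad
\zeta_\ell=\frac{h_{\ell+r}}{h_\ell},
\]
with $\tau_\ell=1$ for $\ell<0$. Let $P_\ell$ be the monic polynomial of degree $n$ annihilated by $\nu_k,\dots,\nu_{k+n-1}$. Let $\Lambda_\ell=\sum_{j=k}^{k+n}c_j\nu_j$, with $c_{k+n}=1$, be the combination that annihilates all polynomials of degree less than $n$. Both exist when $\tau_{\ell-r-1}\ne0$. Cramer's rule and differentiation of $\Lambda_\ell(P_\ell)$ give
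\begin{equation}\label{eq:h}
h_\ell=\nu_{k+n}(P_\ell)=\Lambda_\ell(x^n),\qquad \rmd h_\ell=\sum_{j=k}^{k+n}c_j\,(\rmd\nu_j)(P_\ell).
\end{equation}
In the last formula only the moments are differentiated, since the derivatives of the $c_j$ and of $P_\ell$ drop out by orthogonality.

Under a rescaling, $h_\ell$ is multiplied by the same factor as $m_\ell$, so $\zeta_\ell$ is invariant. Moreover $h_\ell-m_\ell$ depends only on $m_0,\dots,m_{\ell-1}$. Assume that $m_0,\dots,m_{r-1}>0$. It follows that
\begin{equation}\label{eq:chart}
(\hat m_r,\dots,\hat m_{\ell+r})\longmapsto(\zeta_0,\dots,\zeta_\ell)
\end{equation}
is a diffeomorphism from the open set where $\zeta_0,\dots,\zeta_{\ell-1}>0$ onto $(0,\infty)^\ell\times\R$.

\begin{lemma}\label{lem:rec}
For $\ell=[k,n]$,
\begin{equation}\label{eq:rec}
P_{\ell+r+1}=\begin{cases}P_{\ell+r}-\zeta_\ell P_\ell,&k\ge1,\\ xP_{\ell+r}-\zeta_\ell P_\ell,&k=0.\end{cases}
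\end{equation}
Moreover $\hat m_{j+rp}=(T(\zeta)^{(r+1)p})_{jj}$ for $0\le j<r$, and $\pi_n=P_{[0,n]}$.
\end{lemma}

\begin{proof}
The polynomial $P_{\ell+r}$ (or $xP_{\ell+r}$ if $k=0$) minus $P_{\ell+r+1}$ has degree at most $n$ and is annihilated by $\nu_k,\dots,\nu_{k+n-1}$. So it is a multiple of $P_\ell$. Applying $\nu_{k+n}$ shows that the multiple is $h_{\ell+r}/h_\ell$.

By \eqref{eq:rec}, the vector with entries $Q_\ell(z)=z^kP_\ell(z^{r+1})$ satisfies $zQ=TQ$. Hence $Q_\ell$ is the characteristic polynomial of the $\ell\times\ell$ corner of $T$. Iterating the same equation gives
\[
x^p=\sum_n\big(T^{(r+1)p}\big)_{j,[j,n]}\,P_{[j,n]}(x).
\]
Apply $\nu_j$, which annihilates all terms with $n\ge1$.
\end{proof}

Define derivations $\cE$ and $\cD$ on functions of the moments by
\[
\cE m_n=\lambda_nm_n,\qquad \cD m_n=m_{n+r}.
\]

\begin{lemma}\label{lem:ED}
We have $\cE\log\xi_\ell=w_\ell$ and $\cD\log\xi_\ell=\zeta_\ell$.
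\end{lemma}

\begin{proof}
Since $\lambda_{j+rp}=\lambda_j+p$, we have $\cE\log\tau_{[k,n]}=\sum_{j=0}^n(\lambda_{k+j}+j)$. Taking differences gives the first formula. The derivation $\cD$ replaces row $p$ of the determinant by row $p+1$, so only the last row contributes. By Cramer's rule, $\cD\log\tau_\ell$ is the sum of the zeros of $P_{\ell+r+1}$. By \eqref{eq:rec}, this exceeds the sum of the zeros of $P_{\ell+r}$ by $\zeta_\ell$.
\end{proof}

\subsection{A quadratic bracket}

Let $s_e(n)=\frac12\big(\sgn e+\sgn(n-re)\big)$, which vanishes unless $re$ lies weakly between $0$ and $n$. Define
\[
\{m_l,m_n\}=\sum_{e\in\Z}s_e(n-l)\,m_{l+re}\,m_{n-re},\qquad
\{G,H\}=\sum_{l,n}\frac{\partial G}{\partial m_l}\frac{\partial H}{\partial m_n}\{m_l,m_n\}.
\]
This bracket is antisymmetric, and we will not need the Jacobi identity. Put
\[
C(t,x)=\frac{t+x}{2(t-x)} .
\]

\begin{lemma}\label{lem:split}
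For polynomials $\phi$ and $P$ with constant coefficients,
\begin{equation}\label{eq:split}
\begin{aligned}
\{\nu_{j'}(\phi),\nu_j(P)\}={}&(\nu_{j'}\otimes\nu_j)\Big[C(t,x)\big(P(t)\phi(x)-\phi(t)P(x)\big)\Big]\\
&+\sum_{f\in\Z}s_f(j-j')\,\nu_{j'+rf}(P)\,\nu_{j-rf}(\phi),
\end{aligned}
\end{equation}
where $\nu_{j'}$ acts on $t$ and $\nu_j$ acts on $x$. Negative $j'$ is allowed if $\phi=x^q$ with $j'+rq\ge0$.
\end{lemma}

\begin{proof}
Take $\phi=x^q$ and $P=x^p$, and put $l=j'+rq$, $n=j+rp$ and $f=e-(p-q)$. Then
\[
s_e(n-l)=\tfrac12\big(\sgn e+\sgn(p-q-e)\big)+s_f(j-j').
\]
The second summand gives the last sum in \eqref{eq:split}. The first gives the tensor term, by the geometric sum
\[
\sum_e\tfrac12\big(\sgn e+\sgn(p-q-e)\big)\,t^{q+e}x^{p-e}=C(t,x)\,(t^px^q-t^qx^p).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:LC}
For $l<L$,
\begin{equation}\label{eq:LC}
\{h_l,h_L\}=\tfrac12\big(1+\one_{\bar l=\bar L}\big)\,h_lh_L .
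\end{equation}
Consequently, for all $\ell,\ell'\ge0$,
\begin{equation}\label{eq:dual}
\{\log\xi_\ell,\zeta_{\ell'}\}=\one_{\ell=\ell'}\,\zeta_\ell .
\end{equation}
\end{proposition}

\begin{proof}
Let $L=[k,n]$, and write $P$, $\Lambda$, $h$ for $P_L$, $\Lambda_L$, $h_L$. We first show that
\begin{equation}\label{eq:mh}
\{m_l,h\}=\tfrac12\big(1+\one_{\bar l=\bar L}\big)\,m_lh\qquad(0\le l<L).
\end{equation}
Let $q$ be the largest integer in $[0,n]$ with $j':=l-rq\ge k-r$. Then $m_l=\nu_{j'}(x^q)$ and $k-r\le j'<k+n$. By \eqref{eq:h}, the bracket $\{m_l,h\}$ is obtained by multiplying \eqref{eq:split}, with $\phi=x^q$, by $c_j$ and summing over $k\le j\le k+n$. There are three contributions.

The polynomial in the tensor term has degree at most $n$ in $x$, and its coefficient of $x^n$ is $\frac12t^q-\frac12\one_{q=n}P(t)$. Applying $\Lambda$ in $x$ extracts this coefficient, multiplied by $h$. So the contribution is
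\[
\tfrac12h\,m_l-\tfrac12\one_{q=n}\,h\,\nu_{j'}(P).
\]

The terms with $f=0$ carry the factor $\nu_{j'}(P)$, which vanishes if $j'\ge k$. If $j'<k$, then $s_0(j-j')=\frac12$ for every $j$, and they add up to $\frac12\nu_{j'}(P)\Lambda(x^q)$. In both cases their contribution is $\frac12\one_{q=n}\,h\,\nu_{j'}(P)$.

In a term with $f\ne0$, the index $j'+rf$ lies between $j'$ and $j$. It belongs to $[k,k+n]$ because $j'\ge k-r$. So $\nu_{j'+rf}(P)=0$ unless $j'+rf=j=k+n$. Such a term exists exactly when $\bar l=\bar L$, and it equals $\frac12h\,m_l$. This proves \eqref{eq:mh}.

The function $h_l$ depends only on $m_0,\dots,m_l$. It is homogeneous of degree one in the moments of residue $\bar l$, and of degree zero in those of each other residue. So \eqref{eq:mh} and Euler's identity give \eqref{eq:LC}.

From \eqref{eq:LC} and antisymmetry,
\[
\{\log h_l,\zeta_{\ell'}\}=\one_{\ell'\le l\le\ell'+r}\,\zeta_{\ell'} .
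\]
Now $\tau_\ell=h_\ell h_{\ell-r-1}h_{\ell-2r-2}\cdots$, and the interval $[\ell',\ell'+r]$ contains exactly one integer from each class modulo $r+1$. Hence $\{\log\tau_\ell,\zeta_{\ell'}\}=\one_{\ell'\le\ell}\,\zeta_{\ell'}$, which gives \eqref{eq:dual}.
\end{proof}

\section{Integration by Parts for the Chaos}\label{sec:ibp}

From now on the $m_n$ are the moments of the measures \eqref{eq:nu}. If $n=r-d+rp$ with $1\le d\le r$, then
\begin{equation}\label{eq:string}
m_n=\int e^{pu_1}\,\Pi_d(\mathbf u)\,\mu_1(\rmd u_1)\cdots\mu_d(\rmd u_d).
\end{equation}
We call $\mathbf u$ a \emph{string} of length $d$, and $u_i$ its point at level $i$. The goal of this section is the following identity.

\begin{proposition}\label{prop:ward}
Let $n\ge0$ and $N\ge n+r$. Let $F=\varphi(\hat m_r,\dots,\hat m_N)/m_{\bar n}$, where $\varphi$ is smooth and compactly supported. Then
\begin{equation}\label{eq:ward}
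\E\Big[(\lambda_nm_n-m_{n+r})\,F+g\,\{m_n,F\}\Big]=0 .
\end{equation}
\end{proposition}

\subsection{Regularization}

For $\beta\ge2$ the measures $\mu_i^\eps$ were introduced in Definition \ref{def:chaos}. For $\beta<2$ take independent two-sided subordinators $S_i$ with L\'evy measure $w^{-1-1/g}\rmd w$, independent of the fields. Let $\mu_i^\eps$ and $\mu_i$ be the measures whose distribution functions are those of $M_i^\eps$ and $M_i$, composed with $S_i$. Distribution functions are taken to vanish at $0$. We write $\mu_i^0=\mu_i$.

\begin{lemma}\label{lem:approx}
\begin{enumerate}
\item[(i)] Along a sequence $\eps\to0$, almost surely $\mu_i^\eps\to\mu_i$ vaguely, and for every compact interval $I$,
\[
\lim_{\delta\to0}\limsup_{\eps\to0}\ (\mu_i^\eps\otimes\mu_i^\eps)\big\{(u,v)\in I^2:0<|u-v|<\delta\big\}=0 .
\]
\item[(ii)] For $\delta>0$ the random variables
\[
Z^\eps=\sup_{i,\ K\in\Z}\ e^{-\delta|K|}\,\frac{\mu_i^\eps([K,K+1])}{\sup_{[K,K+1]}e^{U_i}},\qquad 0\le\eps\le\tfrac12,
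\]
form a tight family.
\item[(iii)] The integrals \eqref{eq:string} formed with $\mu^\eps$ are finite, even with $e^{pu_1}$ replaced by $\exp(e^{u_1}/10)$. The contribution from outside $[-R,R]^d$ tends to zero in probability as $R\to\infty$, uniformly in $\eps\in[0,\frac12]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\beta\ge2$ this holds because the limit has no atoms. For $\beta<2$ the distribution functions of $M_i^\eps$ converge locally uniformly to a continuous, strictly increasing function. Each jump of $S_i$ therefore gives an atom of fixed mass whose position converges, and distinct jumps have distinct limiting positions. Both assertions follow by dominated convergence over the jumps and over pairs of jumps.

(ii) Let $\mathcal M^\eps$ be $\mu_i^\eps$ if $\beta\ge2$ and $M_i^\eps$ if $\beta<2$, in both cases with $U_i$ replaced by zero. We claim that $\E[\mathcal M^\eps([0,1])^{1/2}]$ is bounded in $\eps$. For $\beta\ne2$ even the mean is bounded.

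For $\beta=2$, Kahane's inequality reduces the claim to the same bound for $\sqrt n\,W_n$. Here $n\approx\log_2(1/\eps)$, and $W_n=\sum_{|x|=n}e^{-V(x)}$ is the mass of the critical Gaussian dyadic cascade. The probability that $V<-A$ somewhere on the tree is at most $e^{-A}$. The expectation of $W_n$ on the complementary event is at most the probability that a centered Gaussian walk stays above $-A$ for $n$ steps, which is $O((1+A)/\sqrt n)$. Taking $A=\log t$ gives $\P(\sqrt n\,W_n>t)=O(t^{-1}\log t)$ for $t\ge2$, and the claim follows.

Let $G_K=\int X_i(u)\psi(u-K)\,\rmd u$. By \eqref{eq:cov}, its variance is $O(1+|K|)$, and the law of $X_i(\cdot+K)-G_K$ does not depend on $K$. So $\mathcal M^\eps([K,K+1])$ is the exponential of a fixed multiple of $G_K$, times a variable whose law does not depend on $K$. By the Cauchy--Schwarz inequality, that variable has a moment of order $\frac14$ bounded in $\eps$. For $\beta<2$ we also use that $\mu_i^\eps([K,K+1])$ is $M_i^\eps([K,K+1])^g$ times a stable variable of fixed law. Markov's inequality and a union bound over $K$ prove (ii) for $\eps>0$. The estimates pass to the limit $\eps=0$.

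(iii) Put $\theta_i=\lambda_{r-i}-\lambda_{r-d}$, which lies in $(0,1)$ for $i<d$. Then
\[
\sum_{i\le d}U_i(u_i)=\lambda_{r-d}\,u_1-e^{u_1}-\sum_{i<d}\theta_i(u_{i+1}-u_i).
\]
Also $\kappa(u_i,u_{i+1})\le\min(1,e^{u_{i+1}-u_i})$. Hence $\Pi_d\,e^{\sum U_i}$ decays exponentially in all the differences $u_{i+1}-u_i$ and as $u_1\to-\infty$, and it contains the factor $\exp(-e^{u_1})$. Sum over unit cubes and apply (ii) with $\delta$ small.
\end{proof}

In particular, the moments of the regularized system converge in probability to the $m_n$ along the sequence in (i).

\subsection{The interaction of two strings}

Let $c(s)=\frac12\coth\frac s2$ and $b(s)=\frac12\tanh\frac s2$, so that $c(u-v)=C(e^u,e^v)$. Put $W_{ii}=-2c$ and $W_{i,i\pm1}=b$, and let $W_{ii'}=0$ otherwise. For strings $\mathbf u$ and $\mathbf v$ of lengths $d$ and $d'$ define
\[
W=\sum_{i\le d,\ i'\le d'}W_{ii'}(u_i-v_{i'}),\qquad \Pi=\Pi_d(\mathbf u)\,\Pi_{d'}(\mathbf v).
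\]
Let $\Pi^*$ be $\Pi$ with $u_1$ and $v_1$ exchanged. The next lemma is where the Cartan matrix is used.

\begin{lemma}\label{lem:exchange}
Let $c_1=c(u_1-v_1)$ and $\sigma=\sgn(d'-d)$. The functions
\[
W\,\Pi\qquad\text{and}\qquad -c_1\,\Pi-\big(c_1+\tfrac\sigma2\big)\,\Pi^*
\]
have the same average over the group generated by the exchanges $u_i\leftrightarrow v_i$, $2\le i\le\min(d,d')$.
\end{lemma}

\begin{proof}
The case $d=d'=1$ is immediate. If $d=1<d'$, then $W=-2c_1+b(u_1-v_2)$, and the claim is the partial fraction identity
\[
b(u_1-v_2)\,\kappa(v_1,v_2)=c_1\,\kappa(v_1,v_2)-\big(c_1+\tfrac12\big)\,\kappa(u_1,v_2).
\]
The case $d'=1<d$ follows, because both functions change sign when the two strings are interchanged.

Now let $d,d'\ge2$. Write $\widetilde W$ and $\widetilde\Pi$ for the corresponding quantities of the strings with their first points removed, and put
\[
c_2=c(u_2-v_2),\qquad J=\kappa(u_1,u_2)\kappa(v_1,v_2),\qquad J^*=\kappa(u_1,v_2)\kappa(v_1,u_2).
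\]
Then $\Pi=J\widetilde\Pi$, $\Pi^*=J^*\widetilde\Pi$ and
\[
W=-2c_1+b(u_1-v_2)+b(u_2-v_1)+\widetilde W .
\]
By induction, $J\widetilde W\widetilde\Pi$ may be replaced by $-c_2J\widetilde\Pi-(c_2+\frac\sigma2)J\widetilde\Pi^*$. Exchanging $u_2$ and $v_2$ in the last term, we may replace it by
\[
\big(-c_2J+(c_2-\tfrac\sigma2)J^*\big)\widetilde\Pi .
\]
Finally,
\[
J\big(b(u_1-v_2)+b(u_2-v_1)\big)=(J-J^*)(c_1+c_2),
\]
since both sides equal $J\,(e^{u_1+u_2}-e^{v_1+v_2})/\big((e^{u_1}+e^{v_2})(e^{u_2}+e^{v_1})\big)$. Adding the terms gives $\big(-c_1J-(c_1+\frac\sigma2)J^*\big)\widetilde\Pi$, as required.
\end{proof}

Let $D_{i,u}$ denote differentiation of a functional of $(\mu_1,\dots,\mu_r)$ in the direction of adding $\delta_u$ to $\mu_i$. Thus $D_{i,u}m_n$ is the integral \eqref{eq:string} with $u_i$ frozen at $u$, and it is zero if $i>d$. When it is nonzero, it is a smooth positive function of $u$ with bounded logarithmic derivative. Put $\Psi_{ii'}(u,v)=D_{i,u}m_n\,D_{i',v}m_l$. Then
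\begin{equation}\label{eq:lip}
|\Psi_{ii}(u,v)-\Psi_{ii}(v,u)|\le \mathrm{const}\cdot\min(1,|u-v|)\,\big(\Psi_{ii}(u,v)+\Psi_{ii}(v,u)\big),
\end{equation}
and $\iint\Psi_{ii'}\,\rmd\mu_i\,\rmd\mu_{i'}\le m_nm_l$. We may therefore define
\begin{equation}\label{eq:B}
\begin{aligned}
B_{n,l}={}&-\sum_i\iint c(u-v)\big(\Psi_{ii}(u,v)-\Psi_{ii}(v,u)\big)\,\mu_i(\rmd u)\,\mu_i(\rmd v)\\
&+\sum_{|i-i'|=1}\iint b(u-v)\,\Psi_{ii'}(u,v)\,\mu_i(\rmd u)\,\mu_{i'}(\rmd v).
\end{aligned}
\end{equation}
The first integrand, with its minus sign, is extended to the diagonal by continuity, where it equals $(\partial_v-\partial_u)\Psi_{ii}$. We have $|B_{n,l}|\le\mathrm{const}\cdot m_nm_l$.

\begin{corollary}\label{cor:B}
For any measures $\mu_1,\dots,\mu_r$ with finite string moments, with or without atoms, $B_{n,l}=\{m_n,m_l\}$.
\end{corollary}

\begin{proof}
Let $n=r-d+rp$ and $l=r-d'+rq$, and put $t=e^{u_1}$, $x=e^{v_1}$. The product measure of the two strings is invariant under the exchanges $u_i\leftrightarrow v_i$, $1\le i\le\min(d,d')$. Hence $B_{n,l}$ is the integral of the average of $t^px^qW\Pi$ over these exchanges. This average extends continuously to the diagonals.

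Apply Lemma \ref{lem:exchange}, and exchange $u_1$ with $v_1$ in the term containing $\Pi^*$. The average becomes that of
\[
\Big(C(t,x)(t^qx^p-t^px^q)-\tfrac\sigma2\,t^qx^p\Big)\,\Pi .
\]
The two averages agree on the diagonals as well, by continuity. The integral of the last expression is the right side of \eqref{eq:split} with $j'=r-d$, $j=r-d'$, $\phi=x^p$ and $P=x^q$. Indeed $|j-j'|<r$, so only $f=0$ contributes there, and $s_0(j-j')=-\sigma/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:ward}}

Let $n=r-d+rp$. In the first three steps $\eps>0$ is fixed, all moments are formed with $\mu^\eps$, and we write $\mu$ for $\mu^\eps$. Since $\varphi$ has compact support, the quantities
\begin{equation}\label{eq:bounds}
m_n|F|,\qquad m_{n+r}|F|,\qquad m_nm_l\,|\partial F/\partial m_l|
\end{equation}
are bounded by a deterministic constant. These bounds give the integrability needed below.

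For $i\le d$ put $\Phi_i(u)=F\cdot D_{i,u}m_n$. Let $\chi$ be a smooth compactly supported function with values in $[0,1]$, and put $\Theta(u)=\chi(u)\Phi_i(u)$ and $Y=X_i^\eps+U_i$.

\medskip\noindent\emph{Step 1: moving a point.} We claim that
\begin{equation}\label{eq:move}
\E\bigg[\int(\partial_u\Theta+Y'\Theta)\,\rmd\mu_i+g\sum_u\mu_i(\{u\})^2\,(\partial_v-\partial_u)D_{i,v}\Theta(u)\big|_{v=u}\bigg]=0 .
\end{equation}
For $\beta\ge2$ there are no atoms, and this is the pathwise identity $\int(\Theta e^Y)'\,\rmd u=0$.

For $\beta<2$ put $\alpha=1/g$. Given the fields, the atoms $(u,w)$ of $\mu_i$ form a Poisson process with intensity proportional to $e^{\alpha Y(u)}\rmd u\,w^{-1-\alpha}\rmd w$. By the Mecke formula, the expectation of a sum over the atoms is an integral against this intensity, with $w\delta_u$ added to $\mu_i$. We have
\[
\int_\R\partial_u\big[e^{\alpha Y(u)}\Theta(u;\mu_i+w\delta_u)\big]\rmd u=0,\qquad
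\int_0^\infty\partial_w\big[w^{1-\alpha}(\partial_u\Theta)(u;\mu_i+w\delta_u)\big]\rmd w=0 .
\]
There is no boundary term in the second identity, because $\alpha<1$ and because $w\,|\partial_u\Theta|$ is bounded by \eqref{eq:bounds}. The two identities give, respectively,
\begin{align*}
\E\sum_{(u,w)}\Big[w\,(\partial_u\Theta+\alpha Y'\Theta)+w^2\,\partial_vD_{i,v}\Theta(u)\big|_{v=u}\Big]&=0,\\
\E\sum_{(u,w)}\Big[(1-\alpha)\,w\,\partial_u\Theta+w^2\,\partial_uD_{i,v}\Theta(u)\big|_{v=u}\Big]&=0 .
\end{align*}
Subtracting the second from the first and multiplying by $g$ gives \eqref{eq:move}.

\medskip\noindent\emph{Step 2: the Gaussian term.} In every phase $\mu_i=e^{X_i^\eps+U_i}N_i$, where $(N_i)$ is independent of the fields. Here $N_i$ is a multiple of Lebesgue measure if $\beta\ge2$, and a stable random measure if $\beta<2$. Let $(A_{ii'})$ be the Cartan matrix. By \eqref{eq:cov},
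\[
\Cov\big((X_i^\eps)'(u),X_{i'}^\eps(v)\big)=g\,\big(W^\eps_{ii'}(u-v)+A_{ii'}\,\eta_\eps'(u)\big).
\]
The function $W^\eps_{ii'}$ is obtained from $W_{ii'}$ by replacing $c$ and $b$ with their mollifications $c_\eps$ and $b_\eps$, which are odd and bounded, and $\eta_\eps$ is the mollification of $\eta$. The covariance is bounded, and shifting the fields by bounded functions preserves \eqref{eq:bounds} up to constants. We may therefore apply Gaussian integration by parts conditionally on $(N_i)$:
\begin{align*}
\E\int(X_i^\eps)'\,\Theta\,\rmd\mu_i={}&g\,\E\sum_{i'}\iint\big(W^\eps_{ii'}(u-v)+A_{ii'}\eta_\eps'(u)\big)\,D_{i',v}\Theta(u)\,\mu_i(\rmd u)\,\mu_{i'}(\rmd v)\\
&+2g\,\E\int\eta_\eps'\,\Theta\,\rmd\mu_i .
\end{align*}
The last term comes from the factor $e^{X_i^\eps(u)}$ in $\mu_i(\rmd u)$. The functional $m_nF$ is unchanged when any $\mu_{i'}$ is multiplied by a constant. So $\Theta$ is homogeneous of degree $-1$ in $\mu_i$ and of degree $0$ in the other measures. By Euler's identity, the terms containing $\eta_\eps'$ cancel.

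\medskip\noindent\emph{Step 3: summing along the string.} Substitute this into \eqref{eq:move}. Let $\chi\uparrow1$ with $\chi'\to0$ uniformly, which is allowed by \eqref{eq:bounds}, and sum over $i\le d$.

The function $\Pi_d$ is invariant under a common translation of its arguments, and $\sum_{i\le d}U_i'(u_i)=\lambda_{r-d}-e^{u_1}$. Hence
\[
\sum_{i\le d}\int(\partial_u\Phi_i+U_i'\Phi_i)\,\rmd\mu_i=(\lambda_nm_n-m_{n+r})F .
\]
In $D_{i',v}\Phi_i(u)$ the derivative falls either on $D_{i,u}m_n$ or on $F$. The first kind of term vanishes for $i'=i$, since $m_n$ is linear in $\mu_i$. For $i'\ne i$ these terms cancel in pairs, since $b_\eps$ is odd. The terms in which the derivative falls on $F$, together with the sum over atoms in \eqref{eq:move}, give
\begin{equation}\label{eq:wardeps}
\E\Big[(\lambda_nm_n-m_{n+r})F+g\sum_l\frac{\partial F}{\partial m_l}\,B^\eps_{n,l}\Big]=0 .
\end{equation}
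Here $B^\eps_{n,l}$ is \eqref{eq:B} with $b$ replaced by $b_\eps$, with $c$ replaced by $c_\eps$ off the diagonal, and with the same value $(\partial_v-\partial_u)\Psi_{ii}$ on the diagonal. We have used that $c_\eps$ is odd, and in particular that $c_\eps(0)=0$.

\medskip\noindent\emph{Step 4: removing the regularization.} Compare $B^\eps_{n,l}$ with $B_{n,l}$, both formed with $\mu^\eps$. By \eqref{eq:lip}, their difference is at most a constant times
\[
\|b_\eps-b\|_\infty\,m_nm_l+\sum_i\iint_{u\ne v}|c_\eps-c|(u-v)\,\min(1,|u-v|)\,\Psi_{ii}(u,v)\,\mu_i^\eps(\rmd u)\,\mu_i^\eps(\rmd v).
\]
The function $|c_\eps-c|(s)\min(1,|s|)$ is bounded uniformly in $\eps$ and $s\ne0$. It tends to zero uniformly on $|s|\ge\delta$ for each $\delta>0$, and $b_\eps\to b$ uniformly. By Lemma \ref{lem:approx}, the difference tends to zero in probability along the chosen sequence. It is also at most a constant times $m_nm_l$.

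By Corollary \ref{cor:B}, $B_{n,l}=\{m_n,m_l\}$, which is a polynomial in the moments and so converges in probability. All terms in \eqref{eq:wardeps} are bounded by \eqref{eq:bounds}. Bounded convergence gives \eqref{eq:ward}. \qed

\section{The Law of the Recurrence Coefficients}\label{sec:law}

\subsection{Stein's equation}

\begin{lemma}\label{lem:ham}
Let $H$ be a smooth function of $m_0,\dots,m_{N-r}$, defined on an open set that is invariant under rescalings. Assume that each rescaling changes $H$ by an additive constant. Let $f$ be a smooth function of $\hat m_r,\dots,\hat m_N$ with compact support inside the region where $H$ is defined. Then
\begin{equation}\label{eq:ham}
\E\big[(\cE H-\cD H)\,f+g\,\{H,f\}\big]=0 .
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:ward} to $F=f\,\partial H/\partial m_n$, which has the required form, and sum over $n\le N-r$. The term
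\[
f\sum_{n,l}\{m_n,m_l\}\,\frac{\partial^2H}{\partial m_n\,\partial m_l}
\]
vanishes by antisymmetry, and the remaining terms are those of \eqref{eq:ham}.
\end{proof}

\begin{lemma}\label{lem:stein}
Let $w>0$, and let $\varrho$ be a finite signed measure on $\R$ such that
\[
\int\big((w-y)f(y)+g\,yf'(y)\big)\,\varrho(\rmd y)=0\qquad\text{for all }f\in C_c^\infty(\R).
\]
Then $\varrho$ is a multiple of $\Gamma_\beta(w)$.
\end{lemma}

\begin{proof}
The hypothesis says that $g(y\varrho)'=(w-y)\varrho$ in the sense of distributions. On each open half-line, $\varrho$ is therefore a multiple of $|y|^{w/g-1}e^{-y/g}\rmd y$. On the negative half-line the multiple is zero, because $\varrho$ is finite. The part on the positive half-line solves the equation on all of $\R$. What remains is a multiple of $\delta_0$ that solves the equation, and it vanishes because $w\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

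By Lemma \ref{lem:approx}(iii) the $\nu_j$ are finite and have an exponential moment. They are nonzero because the $\mu_i$ have full support.

We prove by induction on $\ell$ that $\zeta_0,\dots,\zeta_\ell$ are almost surely defined, and are independent with the stated laws. Suppose that this is known for $\zeta_0,\dots,\zeta_{\ell-1}$, which is vacuous when $\ell=0$. These variables are then almost surely positive, so $\zeta_\ell$ is a well-defined real random variable and $\xi_\ell>0$.

Take $H=\log\xi_\ell$ and $N=\ell+r$ in Lemma \ref{lem:ham}. By \eqref{eq:chart} we may take
\[
f=f_1(\zeta_0,\dots,\zeta_{\ell-1})\,f_2(\zeta_\ell),\qquad f_1\in C_c^\infty((0,\infty)^\ell),\quad f_2\in C_c^\infty(\R).
\]
Lemma \ref{lem:ED} and \eqref{eq:dual} turn \eqref{eq:ham} into
\[
\E\Big[f_1(\zeta_0,\dots,\zeta_{\ell-1})\,\big((w_\ell-\zeta_\ell)f_2(\zeta_\ell)+g\,\zeta_\ell f_2'(\zeta_\ell)\big)\Big]=0 .
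\]
By Lemma \ref{lem:stein}, the measure $\E[f_1;\,\zeta_\ell\in\rmd y]$ is equal to $\E[f_1]\,\Gamma_\beta(w_\ell)$. So $\zeta_\ell$ has law $\Gamma_\beta(w_\ell)$ and is independent of the earlier coefficients. This completes the induction.

Lemma \ref{lem:rec} shows that \eqref{eq:spec} holds with $\hat\nu_j=\nu_j/\nu_j(1)$. A positive sequence satisfying \eqref{eq:spec} is unique, because \eqref{eq:chart} is a bijection and its inverse is given by the right side of \eqref{eq:spec}. The spectral measures are unique, because a measure with an exponential moment is determined by its moments.

It remains to recover the chaos from the $\hat\nu_j$. The measure $\nu_{r-1}$ is the image of $\mu_1$ under $u\mapsto e^u$, and it has full support. For $d\ge2$ the continuous density of $\nu_{r-d}$ with respect to $\nu_{r-1}$ is
\[
x\longmapsto\int\frac{y}{x+y}\,\nu'_d(\rmd y),
\]
where $\nu'_d$ is formed from $\mu_2,\dots,\mu_d$ as in \eqref{eq:nu}. So $\zeta$ determines this function up to a constant factor. The Stieltjes transform is injective, and hence $\zeta$ determines $\nu'_2,\dots,\nu'_r$ up to constant factors. The first of these is the image of $\mu_2$. Repeating the argument recovers $\mu_3,\dots,\mu_r$. \qed

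\subsection{Proof of Corollary \ref{cor:dim}}

By Theorem \ref{th:main} we may assume that $\zeta$ is constructed from the chaos. Each spectral measure then has a positive continuous density with respect to the image of $\mu_1$. For $\beta>2$, the measure $\mu_1$ is a subcritical chaos, multiplied by a positive continuous function, whose field has covariance $2g\log(1/|u-v|)+O(1)$ locally. Such a measure has exact dimension $1-g$; see \cite[Section 4]{RV}. For $\beta=2$ it has no atoms, and for $\beta<2$ it is purely atomic by definition. \qed

\section{The Zeros of the Polynomials}\label{sec:zeros}

We prove Theorem \ref{th:zeros} by applying Lemma \ref{lem:ham} to the logarithms of the zeros. Fix $n$, and put $L=(r+1)n$ and $\pi=\pi_n=P_L$. When $n=0$ we have $\pi_1=x-\zeta_0$ and there is nothing to prove, so assume $n\ge1$.

\subsection{Deterministic facts}

\begin{lemma}\label{lem:osc}
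For every positive sequence $\zeta$, the zeros $x_1>\dots>x_n$ of $\pi$ are simple and positive, and $|\partial\log x_a/\partial\log\zeta_\ell|\le1$.
\end{lemma}

\begin{proof}
For $1\le k\le r$ let $L_k$ be the $n\times n$ lower bidiagonal matrix with ones on the diagonal and subdiagonal $\zeta_{[k,0]},\zeta_{[k,1]},\dots$. Let $R$ be the upper bidiagonal matrix with diagonal $\zeta_{[0,0]},\zeta_{[0,1]},\dots$ and ones above it. By \eqref{eq:rec}, $\pi$ is the characteristic polynomial of $L_1\cdots L_rR$. This matrix is totally nonnegative and invertible, with positive entries next to the diagonal. By the Gantmacher--Krein theorem on oscillatory matrices \cite{GK}, its eigenvalues are simple and positive.

The product $x_1\cdots x_a$ is the spectral radius of its $a$th exterior power. Each $\zeta_\ell$ occupies at most one entry of one factor, so the entries of the exterior power are affine in $\zeta_\ell$ with nonnegative coefficients. The spectral radius of a nonnegative matrix is monotone and homogeneous. Therefore $\partial\log(x_1\cdots x_a)/\partial\log\zeta_\ell$ lies in $[0,1]$, and the bound follows by taking differences.
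\end{proof}

Define
\[
H_a=\log x_a,\qquad y_a=\cD H_a\qquad(1\le a\le n).
\]
The function $H_a$ depends only on $m_0,\dots,m_{L-1}$ and is invariant under rescalings. So the $x_a$ and $y_a$ are smooth functions of $(\zeta_0,\dots,\zeta_{L-1})\in(0,\infty)^L$. The flow of $\cE$ is a dilation of $x$ composed with a rescaling, which gives $\cE H_a=1$.

Applying $\cD$ to the equations $\nu_j(\pi)=0$, $0\le j<n$, shows that $x\pi+\cD\pi$ is annihilated by $\nu_0,\dots,\nu_{n-1}$. It therefore differs from $\pi_{n+1}$ by a multiple of $\pi$. Since
\[
\cD\pi=-\pi\sum_a\frac{x_ay_a}{x-x_a},
\]
equation \eqref{eq:step} holds for some constant $y_0$. Its residue at $x=0$, together with \eqref{eq:rec}, gives
\begin{equation}\label{eq:y0}
y_0=-\pi_{n+1}(0)/\pi_n(0)=\zeta_L .
\end{equation}

\begin{lemma}\label{lem:xy}
For $1\le a,b\le n$ we have $\{H_a,x_b\}=0$ and $\{H_a,y_b\}=\one_{a=b}\,y_a$.
\end{lemma}

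\begin{proof}
Let $\phi_b(x)=\pi(x)/\big(\pi'(x_b)(x-x_b)\big)$ be the Lagrange polynomials. The matrix $\mathsf A=(\nu_j(\phi_b))$, with $0\le j<n$ and $1\le b\le n$, is invertible because $\tau_{L-r-1}\ne0$. Let $(c^b_j)_j$ be the $b$th row of $\mathsf A^{-1}$. The functional $\sum_jc_j^b\nu_j$ agrees with evaluation at $x_b$ on all polynomials of degree at most $n$, since the $\phi_{a}$ and $\pi$ span them. Differentiating $\nu_j(\pi)=0$ gives
\begin{equation}\label{eq:dx}
\rmd x_b=\frac1{\pi'(x_b)}\sum_jc_j^b\,(\rmd\nu_j)(\pi),\qquad\text{and so}\qquad
y_b=\frac1{x_b\pi'(x_b)}\sum_jc^b_j\,\nu_j(x\pi).
\end{equation}

Let $0\le j'<n$, and let $\phi$ have degree at most $n+1$. We compute $\{\nu_{j'}(\phi),x_a\}$ from \eqref{eq:dx} and \eqref{eq:split} with $P=\pi$. The last sum in \eqref{eq:split} vanishes, because $j'+rf$ lies in $[0,n-1]$. In the tensor term the degree in $x$ is at most $n+1$, and the coefficient of $x^{n+1}$ is a multiple of $\pi(t)$. So applying $\nu_{j'}$ in $t$ leaves a polynomial in $x$ of degree at most $n$, which is then evaluated at $x_a$. Since $C(t,x_a)=\frac12+x_a/(t-x_a)$, the result is
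\[
\{\nu_{j'}(\phi),H_a\}=\phi(x_a)\,\nu_{j'}(\phi_a).
\]

Taking $\phi=\pi$ and using \eqref{eq:dx}, we see that the derivation $\{\cdot,H_a\}$ annihilates every $x_b$. Hence it annihilates the coefficients of $\pi$ and of each $\phi_b$. Taking $\phi=x\pi$ shows that it annihilates each $\nu_j(x\pi)$. Taking $\phi=\phi_b$ shows that it maps the $a$th column of $\mathsf A$ to itself and the other columns to zero. It therefore maps the $a$th row of $\mathsf A^{-1}$ to its negative and the other rows to zero. By \eqref{eq:dx}, $\{y_b,H_a\}=-\one_{a=b}\,y_a$.
\end{proof}

\subsection{Proof of Theorem \ref{th:zeros}}

Let $f_0$ be a smooth compactly supported function of $(x_1,\dots,x_n,y_1,\dots,y_n)$. Let $\chi\in C_c^\infty(\R^L)$ be equal to one near the origin. Apply Lemma \ref{lem:ham} with $N=L+r-1$, $H=H_a$ and
\[
f=f_0\cdot\chi\big(K^{-1}\log\zeta_0,\dots,K^{-1}\log\zeta_{L-1}\big).
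\]
The brackets $\{\log\zeta_\ell,\log\zeta_{\ell'}\}$ are constants by Proposition \ref{prop:LC}. Together with Lemma \ref{lem:osc}, this shows that the bracket of $H_a$ with the cutoff factor is $O(1/K)$, uniformly. Letting $K\to\infty$ and using Lemma \ref{lem:xy}, we obtain
\[
\E\Big[(1-y_a)f_0+g\,y_a\,\frac{\partial f_0}{\partial y_a}\Big]=0 .
\]
By Lemma \ref{lem:stein}, each $y_a$ has law $\Gamma_\beta(1)$ and is independent of the zeros and of the other $y_b$, $1\le b\le n$. All these variables are functions of $\zeta_0,\dots,\zeta_{L-1}$. By \eqref{eq:y0} and Theorem \ref{th:main}, $y_0$ is independent of them and has law $\Gamma_\beta(w_L)=\Gamma_\beta(\lambda_n)$. This proves the first assertion, and the law of $\pi_n$ is determined by induction on $n$.

For $\beta=2$, the recursion \eqref{eq:step} is the one solved in \cite[Section 2.1]{FW}. It is shown there that, starting from $\pi_0=1$, it produces zeros with density proportional to
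\[
\prod_{a<b}(x_a-x_b)\,\Big|\det\big(x_a^{\lambda_{j-1}-1}\big)_{1\le a,j\le n}\Big|\,\prod_ae^{-x_a}.
\]
When $\lambda_j=\lambda_0+j/r$, the determinant is $\prod_ax_a^{\lambda_0-1}$ times a Vandermonde determinant in the variables $x_a^{1/r}$. This gives \eqref{eq:MB}. \qed

\begin{thebibliography}{99}\small

\bibitem{AN} T. Alberts and R. Normand, Dimension results for the spectral measure of the circular $\beta$ ensembles, arXiv:1912.07788.

\bibitem{Ao} K. Aomoto, Jacobi polynomials associated with Selberg integrals, \emph{SIAM J. Math. Anal.} 18 (1987).

\bibitem{AKV} A. Aptekarev, V. Kaliaguine and J. Van Iseghem, The genetic sums' representation for the moments of a system of Stieltjes functions and its application, \emph{Constr. Approx.} 16 (2000).

\bibitem{BJRV} J. Barral, X. Jin, R. Rhodes and V. Vargas, Gaussian multiplicative chaos and KPZ duality, \emph{Comm. Math. Phys.} 323 (2013).

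\bibitem{Ber} N. Berestycki, An elementary approach to Gaussian multiplicative chaos, \emph{Electron. Commun. Probab.} 22 (2017).

\bibitem{Bor} A. Borodin, Biorthogonal ensembles, \emph{Nuclear Phys. B} 536 (1999).

\bibitem{Cer} B. Cercl\'e, Three-point correlation functions in the $\mathfrak{sl}_3$ Toda theory II: the Fateev--Litvinov formula, arXiv:2208.12085.

\bibitem{CH} B. Cercl\'e and N. Huguenin, Boundary Toda conformal field theory from the path integral, arXiv:2402.02888.

\bibitem{CRV} B. Cercl\'e, R. Rhodes and V. Vargas, Probabilistic construction of Toda conformal field theories, arXiv:2102.11219.

\bibitem{Che} D. Cheliotis, Triangular random matrices and biorthogonal ensembles, \emph{Statist. Probab. Lett.} 134 (2018).

\bibitem{CN} R. Chhaibi and J. Najnudel, On the circle, Gaussian multiplicative chaos and beta ensembles match exactly, arXiv:1904.00578.

\bibitem{DL} S. Delvaux and A. L\'opez Garc\'ia, High order three-term recursions, Riemann--Hilbert minors and Nikishin systems on star-like sets, arXiv:1202.4000.

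\bibitem{DE} I. Dumitriu and A. Edelman, Matrix models for beta ensembles, \emph{J. Math. Phys.} 43 (2002).

\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, \emph{Ann. Probab.} 42 (2014).

\bibitem{FG} L. Faybusovich and M. Gekhtman, Poisson brackets on rational functions and multi-Hamiltonian structure for integrable lattices, \emph{Phys. Lett. A} 272 (2000).

\bibitem{FKRD} M. Finkelberg, A. Kuznetsov, L. Rybnikov and G. Dobrovolska, Towards a cluster structure on trigonometric zastava, arXiv:1504.05605.

\bibitem{FR} P. J. Forrester and E. M. Rains, Interpretations of some parameter dependent generalizations of classical matrix ensembles, \emph{Probab. Theory Related Fields} 131 (2005).

\bibitem{FW} P. J. Forrester and D. Wang, Muttalib--Borodin ensembles in random matrix theory: realisations and correlation functions, arXiv:1502.07147.

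\bibitem{FLD} Y. V. Fyodorov and P. Le Doussal, Moments of the position of the maximum for GUE characteristic polynomials and for log-correlated Gaussian processes, \emph{J. Stat. Phys.} 164 (2016).

\bibitem{GK} F. R. Gantmacher and M. G. Krein, \emph{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}, AMS Chelsea, 2002.

\bibitem{GSV} M. Gekhtman, M. Shapiro and A. Vainshtein, Cluster algebras and Poisson geometry, arXiv:math/0208033.

\bibitem{GGGM} M. Gisonni, T. Grava, G. Gubbiotti and G. Mazzuca, Discrete integrable systems and random Lax matrices, arXiv:2206.15371.

\bibitem{JSW} J. Junnila, E. Saksman and C. Webb, Decompositions of log-correlated fields with applications, arXiv:1808.06838.

\bibitem{KN} R. Killip and I. Nenciu, Matrix models for circular ensembles, \emph{Int. Math. Res. Not.} (2004).

\bibitem{LN} G. Lambert and J. Najnudel, Subcritical multiplicative chaos and the characteristic polynomial of the C$\beta$E, preprint, 2024.

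\bibitem{LNPZ} G. Lambert, J. Najnudel, E. Paquette and O. Zeitouni, The mass of the critical C$\beta$E chaos, arXiv:2611.38764.

\bibitem{LM} A. L\'opez-Garc\'ia and E. Mi\~na-D\'iaz, Nikishin systems on star-like sets: algebraic properties and weak asymptotics of the associated multiple orthogonal polynomials, arXiv:1606.08047.

\bibitem{Mut} K. A. Muttalib, Random matrix models with additional interactions, \emph{J. Phys. A} 28 (1995).

\bibitem{Nik} E. M. Nikishin, On simultaneous Pad\'e approximants, \emph{Mat. Sb.} 113 (1980).

\bibitem{Pow} E. Powell, Critical Gaussian multiplicative chaos: a review, arXiv:2006.13767.

\bibitem{RV} R. Rhodes and V. Vargas, Gaussian multiplicative chaos and applications: a review, \emph{Probab. Surv.} 11 (2014).

\bibitem{SV} V. Schechtman and A. Varchenko, Arrangements of hyperplanes and Lie algebra homology, \emph{Invent. Math.} 106 (1991).

\bibitem{Vir} B. Vir\'ag, Operator limits of random matrices, \emph{Proceedings of the International Congress of Mathematicians}, Seoul, 2014.

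\end{thebibliography}

\end{document}
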